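\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BC{\mathbb C}
\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\cS{\mathscr S}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\hC{\widehat{\mathcal C}}
\def\cD{\mathcal D}
\def\cT{\mathcal T}
\def\cO{\mathcal O}
\def\one{\mathbf 1}
\def\ve{\varepsilon}
\def\al{\alpha}
\def\ot{\otimes}
\def\SL{\mathrm{SL}}
\def\bA{\bar A}
\def\tA{\tilde A}
\def\se{\mathsf e}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
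\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title[The Chebyshev-Frobenius homomorphism]{The Chebyshev-Frobenius homomorphism for all semisimple groups and all marked 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Chebyshev-Frobenius homomorphism between skein modules for every semisimple group, every complex root of unity, and every marked 3-manifold, closed manifolds included. The construction replaces a Frobenius module by a complex of tilting modules and takes an Euler characteristic. We determine all threading operations which are transparent, and show that the homomorphism is injective for surfaces with boundary. For $\SL_n$, at roots of unity of order prime to $2n$, we prove that it maps the coordinate ring of the character variety of a closed surface of genus at least two isomorphically onto the center of the skein algebra. This confirms a conjecture of Bonahon and Higgins for these surfaces and roots.
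\end{abstract}

\maketitle

\section{Introduction}

\subsection{Skein modules of 3-manifolds}
Let $G$ be a connected semisimple complex group with character lattice $X$ and Weyl group $W$, and let $q$ be a root of unity. The skein module $\cS_q(M)$ of an oriented 3-manifold $M$ is spanned by ribbon graphs in $M$ colored by tilting modules of the quantum group of $G$, modulo the linear relations which hold in a ball. For $G=\SL_2$ it is the Kauffman bracket skein module, and for $G=\SL_n$ it is the skein module of the webs of \cite{CKM}.

A \emph{marked 3-manifold} $(M,\cN)$ has in addition a finite, possibly empty, collection $\cN$ of disjoint oriented intervals in $\partial M$, on which graphs may end. A \emph{boundary condition} $B$ assigns to each interval a module with a good filtration, and determines a skein module $\cS_q(M,\cN;B)$. One choice of $B$ gives the Muller skein modules studied in \cite{LP}, and another gives stated skein modules. See Section~\ref{s.skein}.

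The characters of the indecomposable tilting modules form a basis of $\BC[X]^W$. Coloring a framed oriented knot $K$ by these modules and extending linearly, we get the \emph{threading} $K(x)$ of $K$ by any $x\in\BC[X]^W$. Products of characters correspond to parallel copies, so for $\SL_n$ this is the usual threading by a polynomial.

\subsection{The Chebyshev-Frobenius homomorphism}
Bonahon and Wong \cite{BW} found that threading by a Chebyshev polynomial defines a map between Kauffman bracket skein modules at two roots of unity. L\^e and Paprocki \cite{LP} extended this map to marked 3-manifolds, and Bloomquist and L\^e \cite{BL} to stated skein modules.

For other groups the known results are partial. Higgins \cite{Hi} constructed the map for $\SL_3$ when the order of the root is prime to 6. Kim, L\^e and Wang \cite{KLW} constructed it for $\SL_n$ when every component of $M$ meets $\cN$, and proved the threading formula when $[n]_q!\ne0$. For surfaces without boundary they work with a quotient of the skein algebra. For $\mathrm{PGL}_2$ the map was recently constructed for the closed torus \cite{HSS}. For $G_2$ and $\mathrm{Sp}_{2n}$ transparent elements are known \cite{BBH,HW}. Our main theorem has no restriction on the group, the root, or the manifold.

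Lusztig associates to $(G,q)$ a dual group $G^*$, with character lattice $X^*\subset X$, and a Frobenius functor $\Fr$ from modules over its quasi-classical quantum group to modules over the quantum group of $G$. We write $\cS^*$ for the skein modules of $G^*$.

\begin{theorem}[See Theorem \ref{t.main}]\label{i.main}
Suppose $G$ is a connected semisimple group, $q$ is a complex root of unity, and $(M,\cN)$ is a marked 3-manifold. Any morphism of boundary conditions $\beta:\Fr(B^*)\to B$ determines a linear map
\[
\Phi:\cS^*(M,\cN;B^*)\to\cS_q(M,\cN;B),
\]
natural with respect to embeddings, which threads each knot component colored by $Z$ with the character $\ch Z\in\BZ[X^*]^W\subset\BC[X]^W$.

In particular, suppose $q^{(\al,\al)}$ has the same order $N$ for all roots $\al$, and let $\ve=q^{N^2}$. Then for every $M$ there is a map $\cS_\ve(M)\to\cS_q(M)$ which sends a link threaded by $x_1,\dots,x_r$ to the same link threaded by $\psi^Nx_1,\dots,\psi^Nx_r$. Here $\psi^N(e^\lambda)=e^{N\lambda}$.
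\end{theorem}

The second statement applies to $\SL_n$ at every root of unity, where $\psi^N$ gives the reduced power elementary polynomials of \cite{BH}. For $\SL_2$ we recover the main theorem of \cite{LP}, see Proposition~\ref{p.LP}. The first statement also covers the roots of unity at which $G^*$ has the Langlands dual type.

\subsection{Euler characteristic of a skein}
It is understood that a Chebyshev-threaded strand should be thought of as colored by a Frobenius module, see \cite{KLW,HT}. The difficulty is that such a module is in general not tilting, so it is not an admissible color. The following result removes the difficulty.

\begin{theorem}[See Theorem \ref{t.euler}]
The skein module $\cS_q(M,\cN;B)$ is a natural retract of the skein module of graphs colored by arbitrary finite-dimensional modules. The retraction threads a knot colored by $V$ with $\ch V$.
\end{theorem}

Each module is isomorphic in the derived category to a bounded complex of tilting modules, an observation which goes back to the tilting theory of Ringel \cite{Ri}, see also \cite{BBM}. We color edges by these complexes and take an alternating sum. That the sum is well defined is a form of the Hopf trace formula. For example, for $\SL_2$ and $N\geq 2$ the Frobenius module $L(N)$ is represented by $T(N-2)\to T(N)\to T(N-2)$. The Euler characteristic of this complex is $e^N+e^{-N}$, the $N$th Chebyshev polynomial of $e+e^{-1}$.

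\subsection{Transparency}
We call $x\in\BC[X]^W$ \emph{transparent} if, in every $\cS_q(M,\cN;B)$, the skein $K(x)\cup\Gamma$ does not change when the knot $K$ is passed through an edge of the graph $\Gamma$.

\begin{theorem}[See Theorem \ref{t.transp}]
An element $\sum c_\lambda e^\lambda\in\BC[X]^W$ is transparent if and only if $q^{2(\lambda,\mu)}=1$ for all $\mu\in X$ and all $\lambda$ with $c_\lambda\neq0$.
\end{theorem}

For $\SL_2$ transparent polynomials were classified by L\^e \cite{Le}, and for $G_2$ see \cite{BBH}. For $\SL_n$ the theorem removes the hypothesis $q^{2i}\ne1$, $2\le i\le n/2$, from \cite[Theorem 2]{BH}.

\subsection{Skein algebras of surfaces}
For a compact connected oriented surface $\Sigma$, stacking makes $\cS_q(\Sigma):=\cS_q(\Sigma\times(-1,1))$ an algebra, and $\Phi$ is an algebra homomorphism.

\begin{theorem}[See Theorems \ref{t.inj} and \ref{t.center}]\label{i.center}
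(a) If $\partial\Sigma\neq\emptyset$, then $\Phi:\cS^*(\Sigma)\to\cS_q(\Sigma)$ is injective for all $G$ and $q$.

(b) Suppose $\Sigma$ is closed of genus at least two, $G=\SL_n$, and $q^{1/n}$ is a root of unity of order prime to $2n$. Then $\cS_q(\Sigma)$ is a prime algebra, finite over its center, and $\Phi$ is an isomorphism onto the center.
\end{theorem}

Bonahon and Higgins \cite[Conjecture 16]{BH} conjectured that the center is generated by threaded links and peripheral skeins. Part (b) proves this in the stated range. The center was previously determined for $\SL_2$ in \cite{FKL}, and for $\SL_3$ and punctured surfaces in \cite{KW}. Ganev, Jordan and Safronov \cite{GJS} proved a counterpart of (b) for quantized character varieties defined by Hamiltonian reduction, and the last step of our proof follows their strategy. The new step is to identify the skein algebra with the Hamiltonian reduction. For this we use a finite resolution by modules with good filtrations, an idea adapted from the modular setting of \cite[Section VIII.5]{FS}. We do not determine the center for the torus, for other groups, or at the remaining roots of unity.

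\subsection{Structure of the paper}
Sections \ref{s.quantum} and \ref{s.skein} recall tilting modules and skein modules. The Euler characteristic is constructed in Section \ref{s.euler} and the homomorphism $\Phi$ in Section \ref{s.main}. Section \ref{s.transp} is about transparency. Sections \ref{s.bdry} and \ref{s.closed} treat surfaces with boundary and closed surfaces.

\section{Quantum groups and tilting modules}\label{s.quantum}

\subsection{Setting}
The ground field is $\BC$. Fix $\hbar\in2\pi i\BQ$ and write $q^r=e^{r\hbar}$ for $r\in\BQ$. Fix a $W$-invariant positive definite rational form on $X$ with $(\al,\al)\in2\BZ$ for all roots. For $\SL_n$ we take $(\al,\al)=2$. Let $X_0\subset X$ be the root lattice, $q_\al=q^{(\al,\al)/2}$, and $l_\al=\ord(q_\al^2)$.

Let $\hC$ be the category of $X$-graded integrable modules over Lusztig's divided power quantum group $U$ \cite{Lu}, and $\cC$ the subcategory of finite-dimensional modules. We write $V^U=\Hom(\one,V)$. The $R$-matrix is the product of the operator $q^{(\lambda,\mu)}$ on weight spaces and an ordered product
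\begin{equation}\label{e.R}
\prod_{\al>0}\ \sum_{0\le j<l_\al}c_{\al,j}\,E_\al^{(j)}\ot F_\al^{(j)},\qquad c_{\al,0}=1 .
\end{equation}
The sums are truncated because the $j$th coefficient is a multiple of $\prod_{s=1}^j(q_\al^s-q_\al^{-s})$. We make $\cC$ a ribbon category using the pivotal element which acts in weight $\lambda$ by
\begin{equation}\label{e.piv}
\prod_{\al>0}(-q_\al)^{\langle\lambda,\al^\vee\rangle}.
\end{equation}
This is $K_{2\rho}$ times a sign. For $\SL_2$ it gives the conventions of the Kauffman bracket.

\subsection{Good modules}
For $\lambda$ dominant let $\Delta(\lambda)$, $\nabla(\lambda)$, $L(\lambda)$, $T(\lambda)$ be the Weyl, dual Weyl, simple, and indecomposable tilting modules. Let $\cT\subset\cC$ be the full subcategory of tilting modules. A module $B\in\hC$ is \emph{good} if $\Ext^i(T,B)=0$ for all $i>0$ and $T\in\cT$. Equivalently, $B$ is a directed union of finite-dimensional submodules filtered by dual Weyl modules. We use the following standard facts, which hold at every $q$. See \cite[Chapters 27 and 29]{Lu} and \cite{Doty,Pa,Ri}.
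\begin{itemize}
\item Tilting modules are good, and $\cT$ is closed under duals, tensor products and summands. The module $T(\lambda)$ has $L(\lambda)$ as a composition factor once, and its other factors have lower highest weight.
\item Direct sums and tensor products of good modules are good.
\item The space $\cO_q(G)$ of matrix coefficients is good as a module for $G\times G$.
\end{itemize}

Let $\Ch$ be the category of bounded complexes over $\cT$, let $K^b(\cT)$ be its homotopy category, and let $\cD=D^b(\cC)$, a full subcategory of $D^b(\hC)$. These are ribbon categories. The tensor product, duals and braiding carry the Koszul signs, and the twist acts termwise.

\begin{lemma}\label{l.derived}
(a) If $P\in\Ch$ and $B$ is good, then morphisms $P\to B$ in $D^b(\hC)$ are the same as homotopy classes of chain maps.

(b) The ribbon functor $K^b(\cT)\to\cD$ is an equivalence.

(c) If $B$ is good, there is a surjection $T_B\to B$ with good kernel, where $T_B$ is a direct sum of tilting modules, through which every map from a tilting module to $B$ factors.
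\end{lemma}

\begin{proof}
(a) follows from the vanishing of $\Ext^{>0}(P^i,B)$ by induction on the length of $P$. The same induction shows that the functor in (b) is fully faithful. Its essential image is triangulated, and contains every $L(\lambda)$ by induction on $\lambda$. This proves (b).

For (c), let $T_B=\bigoplus_\lambda T(\lambda)\ot\Hom(T(\lambda),B)$. If $V\subset B$ is finite-dimensional, choose $P\in\Ch$ isomorphic to $V$ in $\cD$. By (a) the inclusion is represented by a chain map $P\to B$, and the image of $P^0$ contains $V$. So $T_B\to B$ is surjective. Its kernel is good by the long exact sequence for $\Ext(T,-)$.
\end{proof}

\subsection{Frobenius functor}\label{s.Fr}
Let $X^*$ be the set of $\lambda\in X$ with $\langle\lambda,\al^\vee\rangle\in l_\al\BZ$ for all $\al$. Let $G^*$ be the group with character lattice $X^*$ and roots $l_\al\al$. It has Weyl group $W$, and we denote its root lattice by $X_0^*$. Let $\cC^*$ be its category of finite-dimensional quantum group modules, formed with the same $\hbar$ and the restricted form. The parameters $q_\al^{l_\al^2}$ are $\pm1$, so $\cC^*$ is semisimple \cite[Section 33.2]{Lu}, and all its objects are tilting.

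For every $G$ and $q$, Lusztig's Frobenius functor
\[
\Fr:\cC^*\to\cC
\]
is a fully faithful braided tensor functor whose image is closed under subquotients, and it preserves the underlying $X$-graded vector spaces. See \cite[Chapter 35]{Lu}, and \cite{Len,Ne} for arbitrary orders. It induces an embedding of the Hopf algebras of matrix coefficients, also denoted by $\Fr$.

We have $(-q_\al)^{l_\al}=-q_\al^{l_\al^2}$. Indeed $q_\al^{l_\al}=\pm1$, and the sign is negative if $l_\al$ is even. Hence $\Fr$ preserves \eqref{e.piv}, and is a ribbon functor.

Suppose $l_\al=N$ for all $\al$. Then $X_0^*\subset NX\subset X^*$. The map $\lambda\mapsto N\lambda$ identifies the category of $G$ at the parameter $N^2\hbar$ with the subcategory of $\cC^*$ of modules with weights in $NX$. We refer to this parameter as $\ve=q^{N^2}$. On characters, $\Fr$ then acts as $\psi^N$.

\section{Skein modules of marked 3-manifolds}\label{s.skein}

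\subsection{Definition}
Let $\cN=\cN_1\sqcup\dots\sqcup\cN_m$. Let $\cA$ be a linear ribbon category and let $H_1,\dots,H_m$ be contravariant linear functors from $\cA$ to vector spaces. An \emph{$\cA$-graph} is a ribbon graph in $M$, in the sense of \cite{Tu}, with edges colored by objects and coupons by morphisms of $\cA$, whose free ends lie along $\cN$. In addition, each $\cN_a$ carries a \emph{state} $s_a\in H_a(V_1\ot\dots\ot V_r)$. Here $V_1,\dots,V_r$ are the colors of the ends on $\cN_a$ in their order, dualized for edges directed away from $\cN_a$, and $r=0$ is allowed.

The skein module $\cS_\cA(M,\cN)$ is spanned by isotopy classes of $\cA$-graphs, modulo the following relations.
\begin{itemize}
\item A graph is multilinear in its coupons and states.
\item The part of a graph in a ball may be replaced by one coupon, colored by its Reshetikhin-Turaev value.
\item A coupon adjacent to $\cN_a$ may be absorbed into the state by means of the functor $H_a$.
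\end{itemize}
The construction is functorial for ribbon functors equipped with maps between the functors $H_a$, and for embeddings of manifolds which identify the markings. It takes disjoint unions to tensor products. We will also use the following invariance property.
\begin{itemize}
\item[($*$)] Passing to a full ribbon subcategory does not change the skein module, provided every object is a summand of a direct sum of objects of the subcategory.
\end{itemize}
The inverse map is obtained by decomposing the identity morphism of each edge.

A \emph{boundary condition} is a tuple $B=(B_1,\dots,B_m)$ of good modules. For $\cA=\cT,\cC,\Ch,K^b(\cT),\cD$ we let $H_a=\Hom(-,B_a)$, with morphisms of the appropriate kind. We put $\cS_q(M,\cN;B)=\cS_\cT(M,\cN)$. The same definition for $G^*$ gives $\cS^*(M,\cN;B^*)$.

\subsection{Examples}\label{s.ex}
For $\SL_n$, the web category of \cite{CKM} is at every $q$ a full subcategory of $\cT$ satisfying ($*$), see \cite{El}. So $\cS_q(M)$ is the web skein module, up to the sign in \eqref{e.piv}. A spin structure identifies the skein modules for the two signs, as in \cite{Ba}. When $[n]_q!\neq0$ it is also Sikora's skein module \cite{Po}.

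If $B_a=\cO_q(G)$ with one of the regular actions, then $H_a(V)=V^*$, and we get the stated skein module. Another choice is the subalgebra $\bigoplus_\lambda\nabla(\lambda)$ of highest weight vectors for the other regular action. In both cases the embedding $\Fr$ of matrix coefficients gives an algebra morphism $\beta:\Fr(B_a^*)\to B_a$.

For $\SL_2$, with $q^{1/2}=\xi$, the second choice is the quantum plane generated by $V=\nabla(1)$. Let $m_k:V^{\ot k}\to\nabla(k)$ be the multiplication. If $D$ is a Temperley-Lieb diagram from $r$ to $k$ points, then $m_kD=0$ when an arc of $D$ joins two of the $k$ points. The remaining $m_kD$ form a basis of $\Hom(V^{\ot r},\nabla(k))$, see \cite{AST}. By ($*$), the skein module is therefore spanned by tangles with the states $m_k$, modulo the Kauffman relations and the vanishing of a trivial arc. This is the module $\cS_\xi(M,\cN)$ of \cite{LP}. In that paper the framing at an end is tangent to $\cN$. We pass to our convention by giving it a right-handed quarter turn at each end.

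\section{Euler characteristic of a skein}\label{s.euler}

We fix $(M,\cN)$ and a boundary condition, and write $\cS_\cA$ for $\cS_\cA(M,\cN)$. A knot $K$ colored by $V$ is denoted by $K_V$.

\begin{theorem}\label{t.euler}
There is a linear map $\chi:\cS_\cC\to\cS_\cT$ with the following properties.

(a) If $\Gamma$ is a $\cT$-graph, then $\chi(\Gamma)=\Gamma$.

(b) The map $\chi$ is compatible with embeddings and disjoint unions of marked 3-manifolds.

(c) $\chi(\Gamma\cup K_V)=\chi(\Gamma)\cup K(\ch V)$, where $\chi(\Gamma)$ is computed in the complement of $K$.
\end{theorem}

\subsection{Graded graphs}
Let $\cT^{\rm gr}$ be the ribbon category of bounded graded objects of $\cT$, with the Koszul sign rule. States are maps of degree zero to $B_a$, which is placed in degree zero. Every object is a direct sum of objects $T\boxtimes L$, where $T\in\cT$ and $L$ is a graded line, and
\[
\Hom(T\boxtimes L,T'\boxtimes L')=\Hom(T,T')\ot\Hom(L,L').
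\]
Consider a graph $\Gamma$ colored by such objects, whose coupons and states are pure tensors. It determines a $\cT$-graph $\Gamma'$ and a graph $\Gamma''$ colored by graded lines. Graded lines form a symmetric category with trivial twist. So contraction along the edges gives a number $\langle\Gamma''\rangle$ which does not depend on the embedding of $\Gamma''$ in $M$. Put
\[
\chi_0(\Gamma)=\langle\Gamma''\rangle\,\Gamma'.
\]
This expression is multilinear. The value of the part of $\Gamma$ in a ball is the tensor product of the values of the parts of $\Gamma'$ and $\Gamma''$. Replacing a part of $\Gamma''$ by its value, or absorbing a coupon into a state, does not change $\langle\Gamma''\rangle$. Thus $\chi_0$ respects the relations, and by ($*$) it defines a map $\cS_{\cT^{\rm gr}}\to\cS_\cT$. Forgetting differentials, we get $\chi_0:\cS_{\Ch}\to\cS_\cT$.

\subsection{Homotopy invariance}

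\begin{lemma}\label{l.hopf}
If a coupon or a state of a $\Ch$-graph $\Gamma$ is null-homotopic, then $\chi_0(\Gamma)=0$.
\end{lemma}

\begin{proof}
A null-homotopic state $P\to B_a$ has the form $hd$ with $h:P^1\to B_a$. It factors through the contractible complex $P^1\xrightarrow{=}P^1$, placed in degrees $0$ and $1$. Pulling the first factor out of the marking, we may assume that a coupon is null-homotopic. We may also assume that $M$ is connected.

Use a coupon to fuse the ends on each $\cN_a$ into one edge, colored by a complex $Q_a$. Put an identity coupon on each knot component. Then isotope all coupons into one ball, and replace the part of the graph in the ball by a single coupon. By moving the ends on the boundary of the ball, we can arrange that this coupon is a chain map
\[
f:P\to P\ot Q,\qquad P=P_1\ot\dots\ot P_k,\quad Q=Q_1\ot\dots\ot Q_m,
\]
where an edge joins the output $P_j$ to the input $P_j$, and the output $Q_a$ runs to $\cN_a$. Null-homotopic maps form a tensor ideal, so
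\[
f=(d_P\ot1)h+hd_P+(1\ot d_Q)h
\]
for some $h$ of degree $-1$.

For $\mathbf i\in\BZ^k$ let $P^{\mathbf i}=P_1^{i_1}\ot\dots\ot P_k^{i_k}$ and $|\mathbf i|=\sum i_j$. Let $Q^{\mathbf 0}=Q_1^0\ot\dots\ot Q_m^0$. If the coupon is colored by any graded map $g$ of degree zero, then $\chi_0$ of the graph is
\[
\tau(g)=\sum_{\mathbf i}(-1)^{|\mathbf i|}\,\Gamma(g_{\mathbf i}).
\]
Here $\Gamma(g_{\mathbf i})$ is the $\cT$-graph whose coupon is the block $P^{\mathbf i}\to P^{\mathbf i}\ot Q^{\mathbf 0}$ of $g$. The sign is the trace of the identity of a line of degree $|\mathbf i|$.

In each summand of $\tau((1\ot d_Q)h)$, a differential $Q_a^{-1}\to Q_a^0$ slides into the state $s_a$. Since $s_a$ is a chain map, the summand is zero.

Write $d_P=\sum_j\partial_j$, where $\partial_j:P^{\mathbf i}\to P^{\mathbf i+\mathbf e_j}$ is $\pm1$ times the differential of $P_j$. Let $h'$ be the block $P^{\mathbf i+\mathbf e_j}\to P^{\mathbf i}\ot Q^{\mathbf 0}$ of $h$. The term of $\tau(h\partial_j)$ with index $\mathbf i$ and the term of $\tau((\partial_j\ot1)h)$ with index $\mathbf i+\mathbf e_j$ are
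\[
(-1)^{|\mathbf i|}\,\Gamma(h'\partial_j)\qquad\text{and}\qquad(-1)^{|\mathbf i|+1}\,\Gamma((\partial_j\ot1)h').
\]
The same block of $\partial_j$ occurs in both. Sliding the differential along the $j$th edge shows that the two terms cancel. Hence $\tau(f)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t.euler}}
Every $K^b(\cT)$-graph, and every relation between such graphs, lifts to $\Ch$. By Lemma~\ref{l.hopf} and multilinearity, $\chi_0$ does not depend on the lift, so it descends to $\cS_{K^b(\cT)}$. By Lemma~\ref{l.derived}(a,b) and ($*$), the map $\cS_{K^b(\cT)}\to\cS_\cD$ is an isomorphism. Define $\chi$ to be the composition
\[
\cS_\cC\longrightarrow\cS_\cD\xleftarrow{\ \cong\ }\cS_{K^b(\cT)}\xrightarrow{\ \chi_0\ }\cS_\cT .
\]
Parts (a) and (b) hold by construction. If $V\cong P$ in $\cD$ with $P\in\Ch$, then
\[
\chi(K_V)=\sum_i(-1)^iK_{P^i}\qquad\text{and}\qquad\sum_i(-1)^i\ch P^i=\ch V.
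\]
Together with (b) this gives (c). \qed

\section{Chebyshev-Frobenius homomorphism}\label{s.main}

\subsection{Formulation of the result}
Let $B^*$ and $B$ be boundary conditions for $G^*$ and $G$, and let $\beta_a:\Fr(B_a^*)\to B_a$ be morphisms. Applying $\Fr$ to all colors and composing the states with the $\beta_a$, we get a map $\Fr_*:\cS^*(M,\cN;B^*)\to\cS_\cC(M,\cN)$.

\begin{theorem}\label{t.main}
For every $G$, $q$ and $(M,\cN)$, the linear map
\[
\Phi=\chi\circ\Fr_*:\cS^*(M,\cN;B^*)\to\cS_q(M,\cN;B)
\]
is compatible with embeddings and disjoint unions, and satisfies
\[
\Phi(\Gamma\cup K_Z)=\Phi(\Gamma)\cup K(\ch Z).
\]
For a thickened unmarked surface it is an algebra homomorphism. If $l_\al=N$ for all $\al$, it induces a map $\cS_\ve(M)\to\cS_q(M)$ which replaces each knot component $K(x)$ by $K(\psi^Nx)$.
\end{theorem}

\begin{proof}
The map $\Fr_*$ is well defined because $\Fr$ is a ribbon functor. It preserves characters, so the first assertions follow from Theorem~\ref{t.euler}. The product of a skein algebra is induced by an embedding of a disjoint union, so $\Phi$ preserves it. The last assertion follows from the last paragraph of Section~\ref{s.Fr}.
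\end{proof}

\subsection{Arcs}
Let $G=\SL_2$ and $q^{1/2}=\xi$. Then $N=\ord(\xi^4)$, and the source of $\Phi$ has Kauffman parameter $\xi^{N^2}$. Take the quantum planes as boundary conditions.

\begin{proposition}\label{p.LP}
After a rescaling of $\beta$, the map $\Phi$ replaces each arc $a$ of a tangle by its $N$th framed power $a^{(N)}$, and threads each knot by the Chebyshev polynomial $T_N$. Thus it is the homomorphism of \cite[Theorem 1.1]{LP}.
\end{proposition}

\begin{proof}
Only the arcs need attention. We compute in $\cS_\cC$. Let $\beta_1:L(N)\to\nabla(N)$ be the degree one part of $\beta$. Since $\beta$ is an algebra map, the image of a state $m_k$ is $\beta_1^{\ot k}$ followed by the multiplication $\nabla(N)^{\ot k}\to\nabla(Nk)$. Slide the maps $\beta_1$ onto the arcs. Each arc becomes two edges colored by $\nabla(N)$, joined at a coupon
\[
(\beta_1\ot\beta_1)\,c:\one\to\nabla(N)\ot\nabla(N),
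\]
where $c$ is a non-degenerate copairing on $L(N)$.

The state $m_{Nk}$ is $m_N^{\ot k}$ followed by the same multiplication. So $a^{(N)}$ has the same description, with the coupon $(m_N\ot m_N)c'$ for a fixed non-degenerate copairing $c'$ on $V^{\ot N}$. Both coupons have a non-zero component in weights $(N,-N)$, and they lie in the one-dimensional space $\Hom(\Delta(N),\nabla(N))$. Hence their ratio is a non-zero constant which does not depend on the arc. Rescaling $\beta_1$ makes it $1$. Now apply Theorem~\ref{t.euler}(a,c).
\end{proof}

\begin{remark}
With the stated boundary conditions, an arc in $\cS_\cC$ with states at its two ends depends only on the corresponding matrix coefficient. Every element of $\cO_q(G)$ is a matrix coefficient of a tilting module, by Lemma~\ref{l.derived}(c). So $\Phi$ acts on arcs by applying $\Fr$ to the matrix coefficient. For $\SL_n$ this is the rule $u_{ij}\mapsto u_{ij}^N$ on which \cite{BL,KLW} are based.
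\end{remark}

\section{Image of $\Phi$ and transparency}\label{s.transp}

Let $X^{\rm tr}=\{\lambda\in X\mid q^{2(\lambda,\mu)}=1\text{ for all }\mu\in X\}$. Since $q^{2(\al,\mu)}=q_\al^{2\langle\mu,\al^\vee\rangle}$, we have $X_0^*\subset X^{\rm tr}\subset X^*$, and $q^{2(\lambda,\mu)}$ defines a pairing of $X^*/X_0^*$ with $X/X_0$.

\begin{theorem}\label{t.transp}
(a) Let $Z\in\cC^*$ be simple of highest weight $\lambda$, and let $V\in\cC$ have weights in $\mu+X_0$. Changing a crossing between edges of a $\cC$-graph $\Gamma$ colored by $\Fr Z$ and $V$ multiplies $\chi(\Gamma)$ by $q^{\pm2(\lambda,\mu)}$, the exponent depending on the sign of the crossing.

(b) An element of $\BC[X]^W$ is transparent if and only if it is supported on $X^{\rm tr}$.
\end{theorem}

For $\SL_2$ and the fundamental colors, the factor in (a) is $\xi^{2N}=\pm1$. This is the (skew-)transparency of \cite{LP}.

\begin{proof}
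(a) The lattice $X_0^*$ is $W$-stable, with basis $l_\al\al$ for $\al$ simple. So $j\al\notin X_0^*$ for any root $\al$ and $0<j<l_\al$. The weights of $Z$ lie in $\lambda+X_0^*$, hence $E_\al^{(j)}$ and $F_\al^{(j)}$ act on $\Fr Z$ by zero for these $j$. By \eqref{e.R}, the double braiding on $\Fr Z\ot V$ is the scalar $q^{2(\lambda,\mu)}$. So the assertion already holds in $\cS_\cC$.

(b) A $W$-invariant element supported on $X^{\rm tr}$ is a linear combination of characters of simple objects of $\cC^*$ with highest weights in $X^{\rm tr}$. It is transparent by (a) and Theorem~\ref{t.euler}(a,c).

Conversely, let $x=\sum c_\lambda e^\lambda$ be transparent and let $\mu$ be dominant. Let $M$ be a thickened annulus with one marking on each side, carrying $T(\mu)$ and its dual. Let $\Gamma$ be the radial arc colored by $T(\mu)$ with identity states, and let $K$ be the core.

For $t$ in the maximal torus we define a linear map from the skein module to $\End_\BC(T(\mu))$. Cut $M$ along a radial rectangle, evaluate the resulting graph, and take the trace over the cut edges with $t$ inserted. This is well defined because $t$ is grouplike and commutes with all morphisms. When the graph is $K(x)\cup\Gamma$, only the diagonal part of the $R$-matrix contributes to the trace. So the two positions of $K$, above and below $\Gamma$, give operators acting in weight $\mu$ by
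\[
\sum c_\lambda t^\lambda q^{(\lambda,\mu)}\qquad\text{and}\qquad\sum c_\lambda t^\lambda q^{-(\lambda,\mu)}.
\]
These agree for all $t$, so $q^{2(\lambda,\mu)}=1$ whenever $c_\lambda\neq0$. The dominant weights generate $X$, which completes the proof.
\end{proof}

\section{Surfaces with boundary}\label{s.bdry}

Let $F$ be $\cO_q(G)$ with the coadjoint action. It is good. The maps $\iota_V:V^*\ot V\to F$, sending a pair to its matrix coefficient, are dinatural in $V\in\cC$.

Let $\Sigma$ be a disk with $k$ bands attached. Put one marking on the disk, with a tilting boundary condition $B$. The case $B=\one$ gives the unmarked skein module. For $\cA=\cT,\cC,K^b(\cT),\cD$, cutting the bands expresses the skein module as a coend \cite{Co,GuJS}:
\begin{equation}\label{e.coend}
\cS_\cA(\Sigma;B)=\int^{V_1,\dots,V_k\in\cA}\Hom(\one,V_1^*\ot V_1\ot\dots\ot V_k^*\ot V_k\ot B).
\end{equation}
For $\cA=\cT$ or $\cC$, the maps $\iota_{V_j}$ induce $\ev:\cS_\cA(\Sigma;B)\to(F^{\ot k}\ot B)^U$.

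\begin{proposition}\label{p.ev}
(a) The map $\ev:\cS_\cT(\Sigma;B)\to(F^{\ot k}\ot B)^U$ is an isomorphism.

(b) On $\cS_\cC(\Sigma;B)$ we have $\ev\circ\chi=\ev$.
\end{proposition}

\begin{proof}
(a) Let $\Theta$ be a linear functor on good modules which is exact and commutes with direct sums. We claim that for every good $C$ the natural map
\begin{equation}\label{e.yoneda}
\int^{T\in\cT}\Hom(T,C)\ot\Theta(T)\to\Theta(C)
\end{equation}
is an isomorphism. For a direct sum of tilting modules this is the Yoneda lemma. In general, two applications of Lemma~\ref{l.derived}(c) give a presentation $T_1\to T_0\to C\to0$ on which both sides are right exact. The claim follows.

Apply the claim to the group $G\times G$, to $C=\cO_q(G)$, and to $\Theta=(B'\ot-\ot B'')^U$. Here $B',B''$ are good, and $G\times G$-modules are restricted to the diagonal. The tilting modules of $G\times G$ are sums of modules $T^*\boxtimes T'$, and $\Hom(T^*\boxtimes T',\cO_q(G))=\Hom(T',T)$. So \eqref{e.yoneda} becomes
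\[
\int^{T\in\cT}(B'\ot T^*\ot T\ot B'')^U\cong(B'\ot F\ot B'')^U.
\]
Apply this to each variable of \eqref{e.coend} in turn.

(b) For a bounded complex $P$ over $\cC$, the maps $\iota_{P^i}$, with the signs occurring in the evaluation $P^*\ot P\to\one$, form a chain map $\iota_P:P^*\ot P\to F$. It is dinatural for chain maps, hence for inverses of quasi-isomorphisms, hence for all morphisms of $\cD$. By \eqref{e.coend}, $\ev$ extends to $\cS_\cD(\Sigma;B)$. On $K^b(\cT)$-graphs this extension is $\ev\circ\chi_0$, by the definition of $\chi_0$.
\end{proof}

\begin{theorem}\label{t.inj}
If $\partial\Sigma\neq\emptyset$, then $\Phi:\cS^*(\Sigma)\to\cS_q(\Sigma)$ is injective.
\end{theorem}

\begin{proof}
By Proposition~\ref{p.ev}(b),
\begin{equation}\label{e.evPhi}
\ev\circ\Phi=\Fr^{\ot k}\circ\ev .
\end{equation}
The right hand side is injective by Proposition~\ref{p.ev}(a) for $G^*$.
\end{proof}

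\section{Center of the skein algebra of a closed surface}\label{s.closed}

\subsection{Setting}
In this section $G=\SL_n$, and $q^{1/n}$ has order $N>1$ prime to $2n$. The case $N=1$ is classical. We take $K_{2\rho}$ as the pivotal element, which by Section~\ref{s.ex} changes neither the skein algebras nor the image of $\Phi$. Then $\cC^*$ is the category of representations of $G$, and the braiding of $\Fr Z$ with any module is the flip.

Let $\Sigma$ be closed of genus $g\geq2$, let $\Sigma^\circ$ be the complement of an open disk, and let $S=\cS_q(\Sigma)$. Let
\[
Y=\Big\{(a_i,b_i)\in G^{2g}\ \Big|\ \prod[a_i,b_i]=1\Big\},
\]
regarded as a scheme. We use the following known facts.

\smallskip
(F1) The scheme $Y$ is reduced, irreducible and normal, of codimension $n^2-1$. See \cite[Theorem 11.1]{Si} for $\mathrm{GL}_n$, which gives the local properties for $\SL_n$ through an \'etale cover, and \cite{RBC} for irreducibility.

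(F2) The small quantum group $u\subset U$ is a factorizable ribbon Hopf algebra, whose $R$-matrix gives the braiding of $\cC$ \cite{Ly}. The invariants $V^u$ form the largest submodule of $V$ pulled back by $\Fr$. The algebra $\cO_q(G)$ is finitely generated and projective over the central subalgebra $\cO(G)$, and its fiber at the identity is $u^*$ \cite{DL}.

(F3) The modules $F$ and $A=F^{\ot2g}$ are algebras in $\hC$, the reflection equation algebra and the moduli algebra of $\Sigma^\circ$, and $\ev$ turns stacking into multiplication. Arcs parallel to $\partial\Sigma^\circ$ define an algebra morphism $\mu:F\to A$, the quantum moment map. See \cite{BBJ1,BBJ2,GuJS}. Let $\se:F\to\one$ be the counit and $F_+=\ker\se$, and put
\[
\bA=A/A\mu(F_+).
\]
By the moment map equation, $\mu(h)$ acts on $\bA$ as $\Psi(h)$, where $\Psi:F\to u^*\to u$ is the Drinfeld map. The map $\Psi$ preserves the counit, and is onto by factorizability.

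(F4) The moduli algebra of a once-punctured surface, formed with a finite-dimensional factorizable ribbon Hopf algebra, is a matrix algebra \cite{Fa}.
\smallskip

The products of $F$ and $A$ differ from those of $\cO_q(G)$ and $\cO_q(G)^{\ot2g}$ by $R$-matrices, which act trivially when one factor is a Frobenius module. Hence $\cO(G)$ is central in $F$, and $Z_0=\cO(G^{2g})$ is central in $A$. By (F2), $A$ is finitely generated and projective over $Z_0$. Its fiber at the identity is the moduli algebra of $u$, a matrix algebra by (F4). On $\cO(G)$, the map $\mu$ is the pull-back along $\prod[a_i,b_i]$. So $\bA$ is a finitely generated $\cO(Y)$-module.

\begin{theorem}\label{t.center}
The algebra $S$ is isomorphic to $\bA^U$. It is prime and finite over its center, and $\Phi$ is an isomorphism from $\cS^*(\Sigma)=\cO(Y)^G$ onto the center.
\end{theorem}

Since $\cO(Y)^G$ is generated by traces, the center is spanned by threaded links.

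\subsection{Handle slides}

\begin{lemma}\label{l.slide}
The algebra $S$ is the quotient of $A^U$ by the image of $(A\ot F_+)^U$ under $a\ot h\mapsto a\mu(h)$.
\end{lemma}

\begin{proof}
By general position, $S$ is the quotient of $\cS_q(\Sigma^\circ)=A^U$ by the relations which slide one edge across the missing disk. Suppose this edge is colored by $T$. We may assume that the rest of the graph avoids a collar of $\partial\Sigma^\circ$. It is then a skein with boundary condition $T^*\ot T$, that is, an element $f\in(A\ot T^*\ot T)^U$. All such $f$ occur, by Proposition~\ref{p.ev}(a).

The two sides of the relation close $f$ by a boundary parallel arc and by a trivial arc. Their difference is the image of $(1\ot\iota_T)f$ under $a\ot h\mapsto a(\mu(h)-\se(h))$. By the proof of Proposition~\ref{p.ev}(a), the elements $(1\ot\iota_T)f$ span $(A\ot F)^U$. Since $F=\BC\oplus F_+$, the lemma follows.
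\end{proof}

The same argument at $q=1$, where taking invariants is exact, gives $\cS^*(\Sigma)=\cO(Y)^G$. At a root of unity taking invariants is not exact, so it is not clear that the natural map $S\to\bA^U$ is injective or surjective.

\subsection{A finite resolution}
Let $V$ be the standard module, let $R_j\subset F$ be the space of matrix coefficients of $V^{\ot j}$, and put
\[
R=\bigoplus_{j\ge0}R_jt^j\subset F[t].
\]
Setting $t=1$ maps $R$ onto $F$. We make $\one$ an $R$-module through this map and $\se$, and let $R_+$ be its annihilator. By an $R$-module we mean an $R$-module in $\hC$.

The algebra $R$ is obtained from the quantum matrix algebra $\cO_q(\mathrm{Mat}_n)$ by restricting from $G\times G$ to the diagonal, an exact functor which the braiding makes monoidal \cite{DM,BBJ1}. The quantum matrix algebra is good for $G\times G$ \cite{Don}, so $R$ is good. It is also a quadratic PBW algebra with Hilbert series $(1-z)^{-n^2}$. Hence it is Koszul \cite{PP}, and its Koszul bimodule resolution, which is equivariant, has length $n^2$. Apply the monoidal functor to this resolution and tensor with $\one$ on the right. We obtain an exact sequence of $R$-modules
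\begin{equation}\label{e.koszul}
0\to R\ot J_{n^2}\to\dots\to R\ot J_1\to R\to\one\to0,\qquad J_i\in\cC.
\end{equation}
The $J_i$ need not be good. The next lemma corrects this.

\begin{lemma}\label{l.res}
There is a finite resolution $0\to Q_d\to\dots\to Q_0\to\one\to0$ in which each $Q_i$ is a summand of an $R$-module $R\ot T_i$, with $T_i$ a direct sum of tilting modules. Moreover $Q_0=R$ and $Q_1=R\ot T_1$.
\end{lemma}

\begin{proof}
Put $Q_0=R$ and $C_1=R_+$, which is good since $R=\BC\oplus R_+$. Given a good $R$-module $C_i$, choose $T_i\to C_i$ as in Lemma~\ref{l.derived}(c). Let $Q_i=R\ot T_i$, and let $C_{i+1}$ be the kernel of the surjection $Q_i\to C_i$. The module $Q_i$ is good and every map from a tilting module to $C_i$ lifts to it. So $C_{i+1}$ is good.

For $J\in\hC$ and an $R$-module $C$ we have $\Ext^j_R(R\ot J,C)=\Ext^j(J,C)$. Each $J_i$ is isomorphic in $\cD$ to a bounded complex of tilting modules. So there is a number $c$ such that $\Ext^j(J_i,C)=0$ for all $j>c$, all $i$, and all good $C$. By \eqref{e.koszul}, $\Ext_R^j(\one,C)=0$ for $j>c+n^2$ and all good $R$-modules $C$. Also $\Ext^j_R(Q_i,C)=0$ for $j>0$ and such $C$. Dimension shifting gives
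\[
\Ext^1_R(C_d,C_{d+1})=\Ext_R^{d+1}(\one,C_{d+1})=0
\]
for large $d$. Then $C_d$ is a summand of $R\ot T_d$, and we end the resolution with $C_d$.
\end{proof}

\subsection{Comparison with the Hamiltonian reduction}

\begin{proposition}\label{p.compare}
The $\cO(Y)$-module $\bA$ is non-zero and torsion-free, and the natural map $S\to\bA^U$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $p=1+t+\dots+t^{n-1}$, $\tA=A[t,p^{-1}]$ and $\Lambda=Z_0[t,p^{-1}]$. The map $\mu$ extends to $R\to\tA$. Since $V^{\ot n}$ contains $\one$, we have $t^n-1\in R_+$. As $p$ is invertible, $\tA\ot_R\one=\bA$, with $t$ acting as $1$.

By \eqref{e.koszul}, $\Tor^R(\tA,\one)$ is the homology of a complex $\tA\ot J_\bullet$ of finitely generated projective $\Lambda$-modules, of length $n^2$. If a central element $r\in R$ has image in $\Lambda$, then this image acts on the homology as the scalar by which $r$ acts on $\one$. We apply this to $r=t^n$ and to $r=x_{ij}t^N$, where the $x_{ij}\in\cO(G)$ are the matrix entries. The latter elements lie in $R$ because $\Fr V$ is a subquotient of $V^{\ot N}$. It follows that the homology is supported on $Y\times\{1\}$, which has codimension $n^2$.

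The ring $\Lambda$ is regular, so the acyclicity lemma \cite{PS} gives
\begin{equation}\label{e.tor}
\Tor_i^R(\tA,\one)=0\qquad\text{for }i>0 .
\end{equation}
Thus $\bA$ has projective dimension at most $n^2$ over $\Lambda$. By the Auslander-Buchsbaum formula its associated primes have height at most $n^2$. Since $Y$ is reduced and irreducible, $\bA$ is torsion-free over $\cO(Y)$.

The modules $Q_i$ of Lemma~\ref{l.res} are projective over the underlying algebra of $R$. By \eqref{e.tor}, $\tA\ot_RQ_\bullet$ is a finite resolution of $\bA$. Its terms are good, being summands of the $\tA\ot T_i$. The cokernel of an injection between good modules is good. Starting from the left end, we see that all the images in this resolution are good. So it stays exact on taking invariants. In particular,
\[
(\tA\ot T_1)^U\to\tA^U\to\bA^U\to0
\]
is exact. Now set $t=1$. We find that $A^U\to\bA^U$ is onto, and that its kernel lies in the image of $(A\ot T_1)^U$. Since $T_1$ maps into $F_+$, the kernel lies in the image of $(A\ot F_+)^U$. The opposite inclusion is clear. By Lemma~\ref{l.slide}, $S\cong\bA^U$.

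Finally, an embedding of the thickened surface in a ball sends the empty skein to $1\in\BC$. So $S\ne0$, and hence $\bA\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{t.center}}
By Proposition~\ref{p.compare}, the map $\cO(Y)\to\bA$, $f\mapsto f\cdot1$, is injective. By \eqref{e.evPhi}, its restriction to $\cO(Y)^G$ is $\Phi$. So $\Phi$ is injective, and its image is central.

Let $E=\bA^u$. By (F3), $E$ is the set of elements of $\bA$ killed by $\mu(F_+)$. Hence $E=\End_A(\bA)^{\rm op}$. It is a $G$-equivariant algebra, finitely generated and torsion-free as an $\cO(Y)$-module, and $E^G=S$. In particular $S$ is finite over $\cO(Y)^G$.

Let $k=\BC(Y)$, and denote extension of scalars to $k$ by a subscript. The locus where $A$ is Azumaya over $Z_0$ is open and contains the identity, which is a point of $Y$. So it contains the generic point of $Y$, and $A_k$ is central simple over $k$. As $\bA_k\ne0$, the algebra
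\[
E_k=\End_{A_k}(\bA_k)^{\rm op}
\]
is central simple over $k$ as well.

We claim that $S$ spans $E_k$ over $k$. The weights of $E$ lie in $X_0\cap NX$, which equals $NX_0$ because $N$ is prime to $n$. So the center of $G$ acts trivially on $E$. Let $\rho\in Y$ be an irreducible representation. Its orbit is closed, and is a free orbit of $\mathrm{PGL}_n$. The invariants of the restriction of $E$ to this orbit therefore map isomorphically onto the fiber $E_\rho$. Since $G$ is reductive, $S=E^G\to E_\rho$ is onto. The claim follows from Nakayama's lemma.

Thus $S$ is a subalgebra of a central simple algebra and spans it over the center. So $S$ is prime, and every central element $z$ of $S$ lies in $k$. Since $z\in E$, it is integral over $\cO(Y)$. By normality $z\in\cO(Y)$, and being invariant it lies in $\cO(Y)^G$. This is the image of $\Phi$. \qed

\end{document}
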